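\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{rems}[subsection]{Remarks}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cb}{\overline{C}}
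\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spec}{Spec}

\begin{document}
\title[Transversality of sections on abelian schemes]{Transversality of sections on abelian schemes\\
with applications to greatest common divisors\\ and linear series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension at least two over the function
field of a curve in characteristic zero, with Zariski dense symplectic
monodromy, and let $Z$ be any proper subvariety. We prove that the
multiples of a section are transverse to $Z$ outside one finite set of
fibers. In codimension at least two, this means that they miss $Z$. We
also bound the total multiplicity of the non-transverse intersections of
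a section with $Z$, independently of the section. This gives gcd and
$abc$ inequalities with a bounded error term, where Vojta's conjectures
allow a small multiple of the height. The proof is $p$-adic and uses no
heights.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the way in which the sections of a family of abelian
varieties meet a fixed subvariety. Ulmer and Urz\'ua \cite{UU} and,
independently, Corvaja, Demeio, Masser, and Zannier \cite{CDMZ} showed
that the multiples of a non-torsion section of an elliptic surface are
tangent to the zero section in only finitely many fibers. We prove a
theorem of the same strength in every higher dimension, with an arbitrary
subvariety in place of the zero section.

Fix an algebraically closed field $k$ of characteristic zero, a smooth
projective curve $\Cb$ over $k$ with function field $K$, and an abelian
variety $A$ over $K$ of dimension $g$. We say that $A$ has \emph{full
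monodromy} if the Galois group of $K$ acts on a Tate module of $A$
through a Zariski dense subgroup of $\Sp_{2g}$. This is the generic
situation. It holds for every non-isotrivial elliptic curve, and for the
Jacobian of $y^2=(x-t)f(x)$ whenever $f$ is square-free of degree $2g$
\cite[Ch.~10]{KS}. It implies that $A(K)$ is finitely generated, by the
Lang--N\'eron theorem.

Let $Z\subsetneq A$ be a reduced closed subscheme. We also write $Z$ for
its closure in the N\'eron model $\cN\to\Cb$, and we view points of $A(K)$
as sections of $\cN$. For $Q\in A(K)\setminus Z$, the scheme-theoretic
preimage $Q^*Z$ is an effective divisor on $\Cb$. We call $Q$
\emph{transverse to $Z$ over $t$} if either $Q(t)\notin Z$, or $Z$ is a
divisor near $Q(t)$ and $\ord_tQ^*Z=1$. Put
\[T(Q)=\{t\in\Cb\mid Q\text{ is not transverse to $Z$ over $t$}\}.\]

\begin{thm}\label{thm:finite}
Suppose that $g\ge2$ and that $A$ has full monodromy. For every
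$P\in A(K)$, the set
\[\bigcup_{n\in\Z,\ nP\notin Z}T(nP)\]
is finite. More generally, $\bigcup_{Q\in\Gamma\setminus Z}T(Q)$ is finite
for every subgroup $\Gamma\subset A(K)$ of rank less than
$\max(2,\codim Z)$.
\end{thm}

Nothing is assumed about the singularities of $Z$ or about the torsion
points it contains. Our second result applies to the whole Mordell--Weil
group, whatever its rank.

\begin{thm}\label{thm:bounded}
Suppose that $g\ge2$ and that $A$ has full monodromy. There is a constant
$M$ such that
\[\sum_{t\in T(Q)}\ord_tQ^*Z\le M
\qquad\text{for all }Q\in A(K)\setminus Z.\]
In particular:
\begin{enumerate}
\item If $\codim Z\ge2$, then $\deg Q^*Z\le M$.
\item If $Z$ is a divisor, then $\deg(Q^*Z)_{\mathrm{red}}\ge\deg Q^*Z-M$.
\end{enumerate}
\end{thm}

\begin{rem}
In (1), $\deg Q^*Z$ is the generalized greatest common divisor of
Silverman \cite{Sil}, and (2) is an $abc$ inequality with truncation at
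level one. Vojta's conjectures predict both with an error
$\epsilon h(Q)+O(1)$. See Yamanoi \cite{Yam} for the analogous results on
holomorphic curves, and G.~Gao \cite{Gao} for recent work over function
fields. Ulmer and Urz\'ua pointed out that on an elliptic surface their
theorem gives a bounded error where these conjectures give only $o(n^2)$.
Theorem~\ref{thm:bounded} shows that this persists in every dimension.
The bound on each individual multiplicity is due to Buium \cite{Bu94};
what is new is the bound on the number of points.
\end{rem}

\begin{rems}\mbox{}
\begin{enumerate}
\item When $Z$ is the zero section, Theorem~\ref{thm:finite} is a case of
the relative Manin--Mumford theorem \cite{MZ,GH}, of which we thus obtain
a $p$-adic proof. When $Z$ is another section, see \cite{BC}, and
\cite{GHT} for products of elliptic surfaces. Ottolini \cite{Ott} extended
the theorem of \cite{UU,CDMZ} to tangencies between a curve and subgroup
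schemes. All of these results concern the intersections of one fixed
curve, or of one fixed subvariety, with subgroup schemes of finite
relative dimension $0$ or with subgroups meeting a curve. To our
knowledge, Theorems~\ref{thm:finite} and \ref{thm:bounded} were not known
even for a curve in its Jacobian.
\item For $\codim Z\ge2$, finiteness is predicted by Pink's conjecture
\cite{Pink}, applied to $P\times Z\subset A\times A$ and the subgroups
$y=nx$. Barroero, Capuano, Ge, and Tropeano \cite{BCGT} formulate a
relative Mordell--Lang conjecture of this kind and prove a case of it for
images of sections. For constant abelian varieties, see \cite{BDK} and the
recent proof of the abelian Zilber--Pink conjecture \cite{OAI}. According
to \cite{ZP}, Alp\"oge has announced Pink's conjecture in general, but the
proof has not been published. It would give the finiteness in codimension
at least two. Pink's conjecture does not address tangency to divisors.
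\item We do not treat smaller monodromy groups; full monodromy is
essential in Lemma~\ref{lemma:ideals}. For groups of larger rank than in
Theorem~\ref{thm:finite}, we bound each $T(Q)$ but do not prove that their
union is finite. The constants are not effective.
\end{enumerate}
\end{rems}

We give two applications. When $g=1$ and $Z$ is the zero section, the
divisors $(nP)^*Z$ form an elliptic divisibility sequence. The first
application is the analogue of the square-freeness theorem of \cite{UU}.

\begin{cor}\label{cor:eds}
In the situation of Theorem~\ref{thm:finite}, let $Z$ be a divisor and let
$P$ have infinite order. Then $D_n=(nP)^*Z$ is defined for all but finitely
many $n$. The set of $n$ for which $D_n$ is not reduced is the union of a
finite set and finitely many arithmetic progressions.
\end{cor}

\begin{cor}\label{cor:series}
Let $X$ be a curve of genus $g\ge2$ over $K$ whose Jacobian has full
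monodromy. Let $L$ and $L'$ be line bundles on $X$ with $\deg L=0$ and
$0\le\deg L'\le g-2$. Then all but finitely many $t\in\Cb$ have the
following property: for every $n\in\Z$ with $H^0(X,L'\otimes L^n)=0$, we
also have $H^0(X_t,L'_t\otimes L_t^n)=0$.
\end{cor}

\subsection{Plan of the paper}
The usual approach to unlikely intersections would require a bound for $n$
in terms of the degree of $t$, which resembles an effective Mordell--Lang
theorem. We avoid this by treating $n$ as a $p$-adic parameter.

Section~\ref{s:prelims} expresses non-transversality as a condition of
codimension two on the universal vector extension, and derives a
transcendence statement from the Ax--Schanuel theorem.
Section~\ref{s:aux} constructs an auxiliary section that vanishes to high
order at the points in question, in the spirit of \cite{Yam}, and computes
the differential ideal that it generates. Section~\ref{s:disc} is the main
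step. It compares two Gauss norms of the auxiliary section and so bounds
the number of non-transverse points in a $p$-adic residue disc, however
divisible by $p$ the integer $n$ may be. Bounding ramification as a step
towards finiteness goes back to Coleman \cite{Col}.

In Section~\ref{s:frobenius} we show that only finitely many residue discs
occur, and deduce Theorem~\ref{thm:bounded}. This step uses a relative
form of Buium's differential characters \cite{Bu95}. Arithmetic jets were
applied to the Zilber--Pink conjecture in a fixed abelian variety by Dogra
and Pandit \cite{DP} and by Dogra and Saha \cite{DS}, and Dogra \cite{Dog}
combined $p$-adic integrals in families with Ax--Schanuel.
Section~\ref{s:finite} contains the proof of Theorem~\ref{thm:finite}, and
Section~\ref{s:apps} those of the corollaries.

\section{Preliminaries on logarithms and monodromy}\label{s:prelims}
From now on, $g\ge2$ and $A$ has full monodromy.

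\subsection{Reductions}\label{ss:reductions}
Our data, including generators of $A(K)$, descend to a countable
algebraically closed field, so we may assume that $k=\C$. A finitely
generated group is a finite union of cosets of a torsion-free subgroup.
After translating $Z$, it therefore suffices to prove both theorems for
the points of a group $\Gamma=\Z P_1\oplus\cdots\oplus\Z P_\rho$ with
$\rho\ge1$.

We may also replace $\Cb$ by a finite cover, keeping $\Gamma$. The
monodromy remains full, and transversality is unaffected outside a finite
set. By the N\'eron mapping property, the multiplicities of $Q^*Z$ do not
decrease.

\subsection{The universal vector extension}
Choose an affine open $C\subset\Cb$ over which $A$ extends to an abelian
scheme $\cA$ and which has an \'etale coordinate $x$. Put $\partial=d/dx$.
Let
\[0\to\omega\to G\to\cA\to0\]
be the universal vector extension \cite{MM}; note that $\dim G=2g+1$. Its
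relative Lie algebra $\cH\supset\omega$ is the de Rham homology of $\cA$,
with Gauss--Manin connection $\nabla$. We shrink $C$ so that $\cH$ is
free. Analytically $G=\cH/H$, where $H$ is the local system of integral
homology. The monodromy of $H$ is Zariski dense in $\Sp=\Sp_{2g}$.

Suppose that $y:S\to G$ lies over $t:S\to C$, and let $\mu$ be a local
logarithm of $y$. Then
\[\nabla y:=\nabla\mu\in t^*\cH\otimes\Omega^1_S\]
is independent of $\mu$ and additive in $y$. It is the pull-back of an
algebraic $\cH$-valued $1$-form on $G$, whose restriction to each fiber is
the Maurer--Cartan form; see \cite{MM} and the appendix of \cite{BP}.

As $C$ is affine, we can lift each $P_j$ to a section of $G$, which we
also call $P_j$. This lifts $\Gamma$. For $n\in\Z^\rho$, put
$Q_n=\sum n_jP_j$. There is a unique vector field $D$ on $G\times\A^\rho$
that lifts $\partial$, kills the coordinates $n_j$, and whose integral
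curves satisfy
\[\nabla_\partial y=\sum n_j\nabla_\partial P_j.\]
We call these curves \emph{leaves}. Thus $(Q_n,n)$ is a leaf for each
$n\in\Z^\rho$.

Write $Z=Z_1\cup Z_2$, where $Z_1$ is the union of the components of
codimension one and $Z_2$ is the union of the others. Define a closed
subset $Y\subset G\times\A^\rho$ as follows. A point $(y,n)$ is in $Y$ if
$y$ lies over $Z_2$, or if $y$ lies over $Z_1$ and $(D\theta)(y,n)=0$ for a
local equation $\theta$ of $Z_1$. For $t\in C$ and $Q_n\notin Z$, we have
\[t\in T(Q_n)\iff(Q_n(t),n)\in Y.\]
We call such a pair $(t,n)$ a \emph{solution}. For each $n$ there are only
finitely many solutions.

\begin{lemma}\label{lemma:theta}
There are only finitely many irreducible curves $\Sigma\subset C\times C$
dominating both factors on which the monodromy of
$\mathrm{pr}_1^*H\oplus\mathrm{pr}_2^*H$ is not Zariski dense in
$\Sp\times\Sp$.
\end{lemma}

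We write $\Theta$ for the union of these curves.

\begin{proof}
After an isogeny and a finite \'etale cover, we have a non-constant map
$\phi$ from $C$ to the Siegel modular variety of level $3$. Let $C'$ be the
Zariski closure of its image, and let $\mathfrak D$ be an irreducible
component of the preimage of $C'$ in the Siegel space. Let
$\Delta\subset\Sp(\R)$ be the stabilizer of $\mathfrak D$, and let
$\Delta_0$ be its intersection with the level $3$ group.

The group $\Delta$ is closed and contains a conjugate of the monodromy
group, so its Lie algebra is an ideal. Since $\mathfrak D$ is a curve and
$g\ge2$, we have $\Delta\ne\Sp(\R)$. Hence $\Delta$ is discrete. The curve
$\Delta_0\backslash\mathfrak D$ is birational to $C'$ and so has finite
area. It follows that $[\Delta:\Delta_0]<\infty$.

Let $\Sigma$ be as in the statement. By Goursat's lemma, its connected
monodromy group is the graph of an automorphism of $\Sp$, and this
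automorphism is inner. So on a finite cover of $\Sigma$, the homomorphisms
from $\mathrm{pr}_1^*H_\Q$ to $\mathrm{pr}_2^*H_\Q$ form a line. By the
theorem of the fixed part, this line has type $(0,0)$. It is thus spanned
by an isogeny, which is a similitude for the polarizations because $H$ is
absolutely irreducible.

Therefore $\Sigma$ lifts locally to the graph in
$\mathfrak D\times\mathfrak D$ of some $\gamma\in\Sp(\R)$, and
$\gamma\in\Delta$ by analytic continuation. The Zariski closure of
$(\phi\times\phi)(\Sigma)$ depends only on the coset $\Delta_0\gamma$.
Since $\phi$ is quasi-finite, the lemma follows.
\end{proof}

\begin{lemma}\label{lemma:monodromy}
Let $V$ be a smooth irreducible variety, and let $t_0,\dots,t_r:V\to C$ be
dominant maps such that $(t_i,t_j)$ does not factor through $\Theta$ for
$i\ne j$. For each $i$, take $\rho_i$ linearly independent sections of
$t_i^*\cA$. Then the direct sum of the $1$-motives
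$[\Z^{\rho_i}\to t_i^*\cA]$ has algebraic monodromy group
$\prod_i(H^{\rho_i}\rtimes\Sp)$.
\end{lemma}

\begin{proof}
This is the argument of Andr\'e \cite{And}. The group surjects onto every
pair of factors $\Sp$, and hence onto $\Sp^{r+1}$. Its intersection with
$\bigoplus H^{\rho_i}$ is a subrepresentation, and the $r+1$
representations $H$ are absolutely irreducible and pairwise
non-isomorphic. If the intersection were proper, it would be killed by a
non-zero integral linear combination $H^{\rho_i}\to H$ for some $i$.

The cocycle of the corresponding combination of sections would then factor
through $\Sp^{r+1}$, so it would be a coboundary over $\Q$. By the theorem
of the fixed part, the extension of variations defined by this section
would split over $\Q$. The section would be torsion, contrary to
independence.
\end{proof}

\subsection{Functional transcendence}
We use the Ax--Schanuel theorem for periods, which is the main theorem of
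Bakker and Tsimerman \cite{BT}; see also \cite[Thm.~A]{BCFN}. Consider an
admissible graded-polarizable variation of integral mixed Hodge structure
on a smooth irreducible variety $V$, with algebraic monodromy group
$\mathbf M$. Let $U$ be an irreducible analytic germ in a horizontal leaf of
the frame bundle of its de Rham bundle. The theorem says that \emph{if $U$
has Zariski dense image in $V$, then the Zariski closure of $U$ has
dimension at least $\dim U+\dim\mathbf M$.}

It follows that a non-constant formal curve in a leaf, with Zariski dense
image in $V$, has a Zariski closure of dimension greater than
$\dim\mathbf M$. Indeed, the formal curve lies in a positive-dimensional
analytic component of the intersection of this closure with the leaf.

By an \emph{arc} we mean a point $(y,n)\in(G\times\A^\rho)(\C[[s]])$ whose
image $t$ in $C$ is non-constant. Choose a horizontal symplectic frame
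$\Pi$ of $t^*\cH$. Choose also sections $\mu$ and $\lambda_j$ of $t^*\cH$
with $\nabla\mu=\nabla y$ and $\nabla\lambda_j=\nabla(P_j(t))$. Put
\[\zeta=\Pi^{-1}\Big(\mu-\sum n_j\lambda_j\Big)\in\C[[s]]^{2g}.\]
The field $\C(n,\zeta)$ does not depend on these choices. We call the arc
\emph{degenerate} if $n$ is a constant in $\Q^\rho$ and
$Ny-Q_{Nn}(t)\in\omega$ for some $N\ge1$ with $Nn\in\Z^\rho$. Below,
$\C(y)$ is the field generated by all the coordinates of $y$, including
$t$.

\begin{prop}\label{prop:AS}
Let $(y_0,n),\dots,(y_r,n)$ be non-degenerate arcs with the same $n$, and
suppose that $(t_i,t_j)$ does not factor through $\Theta$ for $i\ne j$.
Then
\[\trdeg_\C\C(n,y_0,\dots,y_r,\zeta_0,\dots,\zeta_r)>2g(r+1).\]
\end{prop}

\begin{proof}
Call this field $\mathbf F_0$. Let $V$ be a resolution of the Zariski
closure of $(y_0,\dots,y_r,n)$. The formal curve lifts to $V$ with dense
image. Over $V$, consider the sections $P_1(t_i),\dots,P_\rho(t_i),y_i$ of
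$t_i^*\cA$. If they are independent, put $\rho_i=\rho+1$. Otherwise omit
$y_i$ and put $\rho_i=\rho$.

A horizontal frame for the resulting $1$-motives is given by the $\Pi_i$,
the $\lambda_{ij}$, and those $\mu_i$ with $\rho_i=\rho+1$. By
Lemma~\ref{lemma:monodromy} and Ax--Schanuel, the field $\mathbf F$ that
these generate over $\mathbf F_0$ satisfies
\[\trdeg_\C\mathbf F>\sum_i(\dim\Sp+2g\rho_i).\]

Each $\Pi_i$ contributes at most $\dim\Sp$ to
$\trdeg(\mathbf F/\mathbf F_0)$. It remains to see that, for each $i$, one
of the $\rho_i$ logarithms is redundant. If $\rho_i=\rho+1$, then
$\mu_i=\Pi_i\zeta_i+\sum n_j\lambda_{ij}$. If $\rho_i=\rho$, then
$Ny_i=Q_a(t_i)+w$ with $N\ge1$, $a\in\Z^\rho$, and $w\in t_i^*\omega$
defined over $\C(y_i)$. We may take $N\mu_i=\sum a_j\lambda_{ij}+w$, and
then
\[\Pi_i\zeta_i=w/N+\sum_j(a_j/N-n_j)\lambda_{ij}.\]
By non-degeneracy, one of the coefficients $a_j/N-n_j$ is non-zero. Thus
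\[\trdeg(\mathbf F/\mathbf F_0)\le\sum_i\big(\dim\Sp+2g(\rho_i-1)\big),\]
and the proposition follows.
\end{proof}

A \emph{division point} is a multisection $y$ of $G$ such that $Ny=Q_a$
for some $N\ge1$ and $a\in\Z^\rho$. Division points are \'etale over $C$,
and there are countably many of them.

\begin{cor}\label{cor:leaves}
The image in $G$ of a leaf is either Zariski dense or a branch of a
division point. For every $n\in\C^\rho$, the fiber $Y_n$ satisfies
\[\dim Y_n\le2g+1-\max(2,\codim Z)\le2g-1.\]
\end{cor}

\begin{proof}
On a leaf, $n$ and $\zeta$ are constant. If the leaf is non-degenerate,
then it is dense by Proposition~\ref{prop:AS} with $r=0$. Otherwise
$w=Ny-Q_{Nn}$ is a horizontal section of $\cH$ that lies in $\omega$. If
$w$ were non-zero, its analytic continuations would span $\cH$. So $w=0$.

The bound on $\dim Y_n$ could fail only if $D\theta$ vanished on a
component of the preimage of $Z_1$ in $G\times\{n\}$. The smooth locus of
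that component would then be a union of leaves, none of them dense. But
countably many curves cannot cover a variety of dimension $2g$.
\end{proof}

\section{An auxiliary section and its differential ideal}\label{s:aux}
Fix a locally closed embedding of $G$ in a projective space. Let $\cP$ be
the space of restrictions to $G$ of forms of degree $d$, and put
\[\delta=d\deg G,\qquad l=8g\delta.\]
By B\'ezout's theorem, a non-zero $R\in\cP$ has multiplicity at most
$\delta$ at every point of $G$. We apply $D$ to $R$ by using a local
trivialization of $\cO(d)$. By the Leibniz rule, the ideal
$(R,DR,\dots,D^aR)$ does not depend on the trivialization.

\begin{lemma}\label{lemma:aux}
If $d$ is large, then for every $n\in\Z^\rho$ there is a non-zero
$R\in\cP$ such that $D^aR$ vanishes on $Y_n$ for $0\le a<l$. Consequently,
$R(Q_n)$ vanishes to order at least $l$ at $t$ for every solution $(t,n)$.
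\end{lemma}

\begin{proof}
Cover $G$ by finitely many affine open sets, on each of which some linear
form is invertible. In coordinates on one of them, $R$ is a polynomial of
degree $O(d)$, and $D$ raises degrees by $O(1)$. So $D^aR$ has degree
$O(d)$ for $a<l$.

The varieties $Y_n$ have bounded degree and dimension at most $2g-1$. The
vanishing of $D^aR$ on $Y_n$ therefore imposes $O(d^{2g-1})$ linear
conditions, uniformly in $n$. There are $O(d^{2g})$ conditions in all,
whereas $\dim\cP\ge d^{2g+1}/(2g+1)!$. The last assertion holds because
$(Q_n,n)$ is a leaf.
\end{proof}

The conditions on $R$ are linear and are defined over any field of
definition of our data, so $R$ can be chosen over such a field. We now fix
$d$ as in the lemma, and so large that the preimage of $Z$ in $G$ is cut
out by elements of $\cP$.

To obtain estimates that are uniform in $R$, we treat $R$ as a parameter.
Let $\P(\cP)$ be the space of lines in $\cP$, and put
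$B=\A^\rho\times\P(\cP)$. Extend $D$ to $G\times B$ so that it kills the
functions on $B$. For a section $s$ of $G$, let $I_s$ be the ideal of
$s\times B$.

\begin{lemma}\label{lemma:ideals}
Let $s$ be a section of $G$ with $Ns=Q_a$, and put $\nu=a/N$. Let $\fb$ be
a $D$-stable ideal sheaf on $G_K\times B$ that contains a power of $I_s$.
Then
\[\fb=\sum_{b\ge0}J_bI_s^b\]
for some ideal sheaves $J_0\subset J_1\subset\cdots$ on $B$. If
$\fb\supset I_s$, then $\fb$ contains all the functions $n_j-\nu_j$.
\end{lemma}

\begin{proof}
Let $\spec\Lambda\subset B$ be an affine open set. The formal logarithm
$z=\log(y-s)$ identifies the completion of $G_K$ at $s$ with the completion
of $\cH_K$ at $0$. The action of $D$ on the coordinates $z$ is given by
\[\nabla_\partial z=\sum(n_j-\nu_j)\nabla_\partial P_j.\]
So $D$ preserves the polynomial ring $(K\otimes_\C\Lambda)[z]$. We may
regard $\fb$ as a $D$-stable ideal of this ring that contains a power of
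$I_s=(z)$.

Let $L$ be the field of germs of meromorphic functions generated over $K$
by a horizontal frame $\Pi$ and by logarithms $\lambda_j$ of the $P_j$.
Over $L$, make the change of variables
\[z=\Pi\zeta+\sum(n_j-\nu_j)\lambda_j.\]
Then $D\zeta=0$. Our ring becomes $L\otimes_\C\Lambda[\zeta]$, with $D$
acting on the first factor. As the field of constants of $L$ is $\C$, every
$D$-stable $L$-subspace is extended from $\Lambda[\zeta]$. Hence
$L\fb=L\otimes\fb_0$ for an ideal $\fb_0\subset\Lambda[\zeta]$.

Analytic continuation fixes $\fb$, so it preserves $\fb_0$. It acts by
substitutions
\[\zeta\mapsto\gamma\zeta+\sum(n_j-\nu_j)u_j.\]
By Lemma~\ref{lemma:monodromy}, the pairs $(u,\gamma)$ that occur are
Zariski dense in $H_\C^\rho\rtimes\Sp$. So the whole of this group
preserves $\fb_0$.

The representations $\Sym^bH_\C$ of $\Sp$ are irreducible and pairwise
non-isomorphic. Therefore $\fb_0=\sum J_b\,(\zeta)^b$ for an increasing
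sequence of ideals $J_b\subset\Lambda$. Stability under translation is an
algebraic identity in $u$, so it also holds for $u_j=\Pi^{-1}\lambda_j$.
This translation takes $\zeta$ to $\Pi^{-1}z$. Thus
$L\fb=\sum J_b\,(z)^b$, and by faithful flatness the same formula holds
over $K$. Since $J_b=\{f\in\Lambda\mid fI_s^b\subset\fb\}$, these ideals
glue over $B$.

If $\fb\supset I_s$, then $\fb_0\supset(\zeta)$. Stability under
translation then gives $n_j-\nu_j\in J_0$.
\end{proof}

Let $\fa$ be the ideal sheaf on $G\times B$ generated by all the $D^aR$,
where $R$ is now the universal section. A point $(y,n,R)$ is a zero of
$\fa$ exactly when $R$ vanishes on the leaf through $(y,n)$. By
Corollary~\ref{cor:leaves}, $y$ then lies on a division point. So the zero
set of $\fa$ projects to a constructible subset of $G$ that is covered by
countably many curves, and hence by finitely many.

We replace $C$ by a finite \'etale cover over which these finitely many
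division points become distinct sections $s_1,\dots,s_m$. We keep the same
$\cP$, $\delta$, and $l$, so that Lemma~\ref{lemma:aux} remains true. Write
$I_i=I_{s_i}$.

\begin{prop}\label{prop:ideal}
There are ideal sheaves $J_{i,b}$ on $B$, with $J_{i,\delta}=\cO_B$, such
that on $G_K\times B$ we have
\[\fa=\prod_{i=1}^m\ \sum_{b=0}^{\delta}J_{i,b}I_i^b.\]
\end{prop}

\begin{proof}
The subschemes $s_i\times B$ are disjoint over $K$. So $\fa$ is the product
of its components along them, and Lemma~\ref{lemma:ideals} applies to each
component. Suppose that $J_{i,\delta}$ vanished at a point $(n,R)$ of $B$.
Then $J_{i,0},\dots,J_{i,\delta}$ would all vanish there, and $R$ would have
multiplicity greater than $\delta$ along $s_i$. This is impossible.
\end{proof}

\section{Solutions in one residue disc}\label{s:disc}

\subsection{Integral models}
The extension $G$ prolongs to an extension of the N\'eron model by a vector
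bundle on $\Cb$ \cite[I.5]{MM}. Push it out along the inclusion of this
bundle in its twist by a large multiple of $\Cb\setminus C$. We obtain a
smooth commutative group scheme $\cG\to\Cb$ of finite type, smooth over
$\cN$, to which all the $P_j$ and $s_i$ extend as sections. We extend
$\cO(d)$ to a line bundle on $\cG$ in such a way that the elements of $\cP$
are regular.

Spread out all of these data, together with $Y$, $\Theta$, $\nabla$, and
the $J_{i,b}$, over a finitely generated subring $\Lambda_0\subset\C$. We
arrange that $\Cb\setminus C$ is a disjoint union of sections, and we
enlarge $\Lambda_0$ finitely many times below. By Cassels' theorem
\cite{Cas}, $\Lambda_0$ embeds in $\Z_p$ for infinitely many primes $p$.
Choose a large such $p$, and extend the embedding to an isomorphism
$\C\cong\C_p$. \emph{In this section, implied constants do not depend on
$p$, on the residue disc, or on $n$, $R$, and $v$.}

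Let $W=W(\overline\F_p)$. Fix a residue disc of $\Cb$, a center
$t_0\in\Cb(W)$, and a parameter $X$ vanishing at $t_0$. The completed local
ring is then $W[[X]]$. If the disc contains a point of $\Cb\setminus C$, we
take that point as the center and call the disc \emph{bad}. For real $v>0$,
define the Gauss valuation
\[\val_v\Big(\sum a_iX^i\Big)=\min_i(\ord_pa_i+iv).\]
The valuation of an ideal is the minimum of the valuations of its elements.
On $W[[X]]$ we have $\val_{v/2}\le\val_v\le2\val_{v/2}$.

Let $n\in\Z^\rho$, and let $R\in\cP$ be $\Z_p$-integral and not divisible by
$p$; we call such an $R$ \emph{primitive}. Then $\xi=(Q_n,n,R)$ is a
$W[[X]]$-point of $\cG\times B$. For a coherent ideal $\fc$ on
$\cG\times B$, we write $\val_v(\fc)=\val_v(\xi^*\fc)$.

\begin{lemma}\label{lemma:compare}
Fix coherent ideals $\fc$ and $\fc'$ on $\cG\times B$, and enlarge
$\Lambda_0$ suitably. If $\fc'$ agrees on $G_K\times B$ with $\fc$, or with
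the $D$-stable ideal generated by $\fc$, then
$\val_v(\fc')=\val_v(\fc)+O(v)$.
\end{lemma}

\begin{proof}
Suppose first that the two ideals agree over $K$. Then each contains the
product of the other with the ideal of a fixed relative effective divisor
on $\Cb$. A local equation of this divisor vanishes modulo $p$ to bounded
order in $X$, so its valuation is $O(v)$.

For the second case, cover $\cG\times B$ by finitely many affine open sets.
On each of them, multiply $D$ by a non-zero rational function on $\Cb$ so
that it becomes regular and lifts a vector field on $\Cb$ that is regular
on the image of the open set. Over $K$, the ideal $\fc'$ is generated by
boundedly many derivatives of generators of $\fc$. The point $\xi$ factors
through one of the open sets. Since $\xi$ is a leaf, the vector field acts
on pulled-back functions as $u\,d/dX$ with $u\in W[[X]]$. This operator
lowers $\val_v$ by at most $v$. Now apply the first case.
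\end{proof}

For $y\in\cG(W[[X]])$, let $h(y,v)$ be the valuation of the pull-back by $y$
of the ideal of the zero section. We say that $y$ is \emph{formal} if it
reduces to zero at the closed point. If $y$ is not formal, then $h(y,v)=0$.
Put
\[h_i(v)=\val_v(I_i)=h(Q_n-s_i,v).\]
We record three consequences of Lemma~\ref{lemma:compare}.

First, the $D$-stable ideal generated by the ideal of the zero section
contains the $n_j$, by Lemma~\ref{lemma:ideals}. So
\begin{equation}\label{eq:divisible}
h(Q_n,v)\le\min_j\ord_pn_j+O(v).
\end{equation}
Second, $I_i+I_j$ is the unit ideal over $K$ when $i\ne j$. So
\begin{equation}\label{eq:separate}
\min(h_i(v),h_j(v))=O(v)\qquad(i\ne j).
\end{equation}
Third, Proposition~\ref{prop:ideal} gives
\begin{equation}\label{eq:valR}
\val_v(R(Q_n))=\sum_{i=1}^m\ \min_{0\le b\le\delta}
\big(c_{i,b}+b\,h_i(v)\big)+O(v).
\end{equation}
Here $c_{i,b}=\val_v(J_{i,b})\in[0,\infty]$ does not depend on $v$, because
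$n$ and $R$ are constant, and $c_{i,\delta}=0$. In particular,
$R(Q_n)\ne0$ unless $Q_n$ is one of the $s_i$.

The quantity $h(Q,v)$ is unbounded as $Q$ varies. The next lemma shows that
its variation with $v$ is nevertheless bounded.

\begin{lemma}\label{lemma:growth}
For every non-zero $Q\in\Gamma$,
\[h(Q,v)-h(Q,v/2)\le2g+O(v).\]
\end{lemma}

\begin{proof}
In a commutative formal group, multiplication by $p$ has the form
\[[p](U)=pU+p\cdot(\text{terms of degree}\ge2)+(\text{terms of degree}\ge p).\]
For a formal $y$ and any $v>0$, this has two consequences.
\begin{enumerate}
\item[(a)] If $h(y,v)\ge1$, then $h(py,v)=h(y,v)+1$.
\item[(b)] If $h(y,v)<1$, then $h(py,v)<2$.
\end{enumerate}
In (a), the linear term dominates. In (b), we have $h(y,v)=bv$, where
$b\ge1$ is the order of vanishing in $X$ of $y$ modulo $p$. The coordinates
of $y$ lie in $(p,X^b)$, so the non-linear terms of $[p](y)$ lie in
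$(p^2,X^{b+1})$. Hence, in some coordinate of $[p](y)$, the coefficient of
$X^b$ has $p$-adic valuation exactly $1$. Thus $h(py,v)\le1+bv<2$.

Write $Q=p^eQ'$ with $Q'\in\Gamma\setminus p\Gamma$, and put $y_j=p^jQ'$. If
$Q$ is not formal, there is nothing to prove. Otherwise let $j_0\le e$ be
the least index for which $y_{j_0}$ is formal. We claim that
\begin{equation}\label{eq:first}
h(y_{j_0},v/2)\le2g+O(v).
\end{equation}

If $j_0=0$, this follows from \eqref{eq:divisible}. Suppose next that the
disc is bad. Then $Q'$ reduces to an element of order $p^{j_0}$ in the group
of $\F_p$-points of a special fiber of $\cG$. This fiber has dimension $2g$
and a bounded number of components. It therefore has
$O((\sqrt p+1)^{4g})$ points, which is less than $p^{2g+1}$ for large $p$.
So $j_0\le2g$, and \eqref{eq:divisible} applies again.

Finally, suppose that the disc is not bad and that $j_0\ge1$. Then
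$y_{j_0-1}$ reduces to a point of order $p$ in a fiber of $G$ over
$\overline\F_p$. Such a point lies in $\omega$. Indeed, it is the class of a
line bundle with integrable connection $(\mathcal L,\nabla)$ on the dual
abelian variety. The $p$-th tensor power of this pair is the Frobenius
pull-back of $\mathcal L$ with its canonical connection. If that is
trivial, then $\mathcal L$ is trivial by Cartier descent.

We can therefore write $y_{j_0-1}(t_0)=w+u$, where $w\in\omega(W)$ is not
divisible by $p$ and $u$ reduces to zero. The coordinates of $pw$ generate
the ideal $pW$, while those of $pu$ lie in $p^2W$. So the coordinates of
$y_{j_0}(t_0)$ generate $pW$, and $h(y_{j_0},v/2)\le1$. This proves
\eqref{eq:first}.

Now let $j$ be the least index in $[j_0,e]$ with $h(y_j,v/2)\ge1$, or let
$j=e$ if there is no such index. By \eqref{eq:first} and (b), we have
$h(y_j,v/2)\le2g+O(v)$. By (a), each further multiplication by $p$ adds
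exactly $1$ at both $v$ and $v/2$. Therefore
\[h(Q,v)-h(Q,v/2)=h(y_j,v)-h(y_j,v/2)\le h(y_j,v/2)\le2g+O(v).\qedhere\]
\end{proof}

From now on we disregard the finitely many $n$ for which $Q_n$ is one of
the $s_i$. This is harmless for both theorems.

\begin{prop}\label{prop:disc}
There are constants $\epsilon>0$ and $M_0$, independent of $p$, with the
following properties for every $n$ with $Q_n\notin Z$.
\begin{enumerate}
\item Each residue disc contains at most $1/\epsilon$ points of
$T(Q_n)\cap C$.
\item $\ord_tQ_n^*Z\le M_0$ for all $t\in\Cb$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $N\ge1$ such that all the $Ns_i$ lie in $\Gamma$; we may assume that
$p\nmid N$. Multiplication by $N$ is an automorphism of the formal group.
So if $Q_n-s_i$ is formal, then $N(Q_n-s_i)$ is a non-zero element of
$\Gamma$ and $h_i(v)=h(N(Q_n-s_i),v)$. If it is not formal, then $h_i=0$.
In either case, Lemma~\ref{lemma:growth} gives
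$h_i(v)-h_i(v/2)\le2g+O(v)$. By \eqref{eq:separate}, all but at most one of
these differences are $O(v)$.

Let $R$ be primitive and put $f=R(Q_n)\ne0$. By \eqref{eq:valR}, there is a
constant $\kappa>0$ such that
\[\val_v(f)-\val_{v/2}(f)\le2g\delta+\kappa v.\]
Let $x_1,x_2,\dots$ be the zeros of $f$ in the disc, counted with
multiplicity. By Weierstrass preparation, $\val_v(f)$ is a constant plus
$\sum_i\min(v,\ord_px_i)$. Hence
\begin{equation}\label{eq:zeros}
\frac v2\cdot\#\{i\mid\ord_px_i\ge v\}\le2g\delta+\kappa v.
\end{equation}

Take for $R$ a primitive section over $\Z_p$ as in Lemma~\ref{lemma:aux}.
Let $T$ be the set of points of $T(Q_n)\cap C$ in the disc. Each of them is
a zero of $f$ of order at least $l=8g\delta$. So
\[v\cdot\#\{t\in T\mid\ord_pX(t)\ge v\}\le\frac12+\frac{2\kappa v}{l}.\]
Put $\epsilon=l/(8\kappa)$. For $v\le\epsilon$, the right side is less than
$1$.

The set $T$ is stable under Galois conjugation over $W[1/p]$. Suppose that
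some $t\in T$ had $v:=\ord_pX(t)\le\epsilon$. The norm of $X(t)$ lies in
$pW$, so $t$ would have at least $1/v$ conjugates, all with the same
valuation. This contradicts the last inequality. Thus
$\ord_pX(t)>\epsilon$ for all $t\in T$, and taking $v=\epsilon$ proves (1).

For (2), it suffices to consider the points of $T$ and the centers of bad
discs. All of these satisfy $\ord_pX(t)>\epsilon$. Take a primitive $R$
that vanishes on the preimage of $Z$ but not on $Q_n$. Then
$\ord_tQ_n^*Z\le\ord_tf$, which is bounded by \eqref{eq:zeros} with
$v=\epsilon$.
\end{proof}

\section{Frobenius and the proof of Theorem~\ref{thm:bounded}}
\label{s:frobenius}
Put $E=\lceil1/\epsilon\rceil!$. Since $\epsilon$ does not depend on $p$, we
may now fix $p$ to be larger than $E+1$, and larger than the degree of
$\Theta$ over either factor. Let $\pi^E=p$.

By Proposition~\ref{prop:disc}, every solution $(t,n)$ has degree at most
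$1/\epsilon$ over $W[1/p]$. The extension that it generates is therefore
tame, and $t\in\Cb(W[\pi])$. Let $\sigma$ be the automorphism of $W[\pi]$
that fixes $\pi$ and is the Frobenius on $W$. It fixes $\Z_p$, so it
permutes the solutions, and $\sigma(a)\equiv a^p\pmod\pi$ for all $a$.

\begin{prop}\label{prop:discs}
The points $t$ of all solutions $(t,n)$ lie in finitely many residue discs.
\end{prop}

\begin{proof}
Suppose not, and discard the solutions that lie in bad discs. Put
$r=2g+\rho-1$.

\smallskip\noindent\textbf{A quasi-compact space of conjugates:}
Consider the tuples $(y_0,\dots,y_r)$ of points of $G$, with values in a
flat $p$-adically complete $\Z_p[\pi]$-algebra, such that $y_{i+1}$ is
congruent modulo $\pi$ to the image of $y_i$ under the Frobenius of
$G_{\F_p}$. They are represented by a formal scheme $\mathfrak J$ of finite
type. In local coordinates $w$ on $G$, it is obtained by adjoining the
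functions $(w_{i+1}-w_i^p)/\pi$. Its rigid generic fiber $J$ is
quasi-compact. If $y\in G(W[\pi])$, then $(y,\sigma y,\dots,\sigma^ry)$ is a
point of $J$.

Let $t_i:\mathfrak J\to C$ be the image of $y_i$. Modulo $\pi$, the relative
Frobenius is a homomorphism $t_i^*\cA\to t_{i+1}^*\cA$. Since $E<p-1$, the
ideal $(\pi)$ has topologically nilpotent divided powers. The universal
vector extension is a crystal; see \cite{Mes} and \cite[II.1]{MM}. We
therefore obtain a homomorphism of $p$-adic formal groups
\[\Phi_i:t_i^*G\to t_{i+1}^*G\]
over $\mathfrak J$, whose reduction modulo $\pi$ covers the relative
Frobenius. We also write $\Phi_i$ for the induced map
$t_i^*\cH\to t_{i+1}^*\cH$.

We have $\nabla(\Phi_iy)=\Phi_i\nabla y$, and $\Phi_i$ is horizontal on
$\cH$. This is part of the crystalline structure. One can also see it
directly: the difference of the two sides is a homomorphism from a
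universal vector extension to a vector group, so it is zero.

Modulo $\pi$, the point $y_{i+1}-\Phi_iy_i$ lies in $\omega$, and so it is
killed by $p$. We may thus define an analytic section of $t_{i+1}^*\cH$ on
$J$ by
\[\psi_i(y)=p^{-1}\log\big(p(y_{i+1}-\Phi_iy_i)\big).\]
The same formula applied to the tuple $(P_j(t_0),\dots,P_j(t_r))$ defines
$\psi_i(P_j)$. The formula is additive in the tuple, and
\begin{equation}\label{eq:dpsi}
\nabla\psi_i(y)=\nabla y_{i+1}-\Phi_i\nabla y_i.
\end{equation}

Let $S$ be the closed analytic subset of $J\times\{|n|\le1\}$, over $\C_p$,
defined by
\[(y_i,n)\in Y\quad(0\le i\le r),\qquad
\psi_i(y)=\sum_jn_j\psi_i(P_j)\quad(0\le i<r).\]
Each solution $(t,n)$ gives a point of $S$, with $y_i=Q_n(\sigma^it)$.

\smallskip\noindent\textbf{Choosing a formal curve:}
As $S$ is quasi-compact, it has finitely many irreducible components. One
of them, say $S'$, contains solutions from infinitely many residue discs.
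Each $t_i$ is non-constant on $S'$. So is $n$, because each value of $n$ has
only finitely many solutions.

Moreover, for $i<j$, the map $(t_i,t_j)$ does not send $S'$ into $\Theta$.
Otherwise the reduction of $\Theta$ would contain infinitely many points of
the graph of the $(j-i)$-th power of Frobenius, and hence the whole graph.
That graph has degree $p^{j-i}$ over one factor, which our choice of $p$
excludes.

Take a formal curve through a general smooth point of $S'$, in a general
direction. Through $\C_p\cong\C$, it gives arcs $(y_0,n),\dots,(y_r,n)$.
They are non-degenerate because $n$ is non-constant, and no $(t_i,t_j)$
with $i\ne j$ factors through $\Theta$. So Proposition~\ref{prop:AS} applies
to them.

\smallskip\noindent\textbf{Counting parameters:}
By \eqref{eq:dpsi}, the sections
\[\psi_i(y)-(\mu_{i+1}-\Phi_i\mu_i)\qquad\text{and}\qquad
\psi_i(P_j)-(\lambda_{i+1,j}-\Phi_i\lambda_{ij})\]
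are horizontal. The matrix $\Pi_{i+1}^{-1}\Phi_i\Pi_i$ is constant. The
equations defining $S$ therefore show that $\zeta_{i+1}$ is an affine
function of $\zeta_i$ and $n$ with constant coefficients. So all the
$\zeta_i$ lie in $\C(n,\zeta_0)^{2g}$.

By Corollary~\ref{cor:leaves}, each $y_i$ has transcendence degree at most
$2g-1$ over $\C(n)$. The field in Proposition~\ref{prop:AS} thus has
transcendence degree at most
\[\rho+(r+1)(2g-1)+2g=2g(r+1).\]
This contradicts that proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
By Section~\ref{ss:reductions}, it suffices to consider the sections $Q_n$.
Propositions~\ref{prop:disc}(1) and \ref{prop:discs} bound the cardinality
of $T(Q_n)$ independently of $n$. Proposition~\ref{prop:disc}(2) bounds the
multiplicities.
\end{proof}

\section{Proof of Theorem~\ref{thm:finite}}\label{s:finite}
We now assume that $\rho<\max(2,\codim Z)$, and we keep the prime $p$. For
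each $n$, the set $T(Q_n)$ is defined over $\Q_p$ and has bounded
cardinality. So its points have bounded degree over $\Q_p$. There are only
finitely many extensions of $\Q_p$ of bounded degree, so all the solutions
are defined over a single finite extension $F$.

Suppose that infinitely many distinct $t$ occur in solutions. Since
$\Cb(F)$ is compact, they accumulate at some point $t_*\in\Cb(F)$. The group
$\cG_{t_*}(\cO_F)$ is profinite. Hence there is an integer $N\ge1$ such that
all the $NP_j(t_*)$ lie in a small neighborhood of zero, on which $\exp$ and
$\log$ are mutually inverse. The same then holds for $NP_j(t)$ when $t$ is
in a small closed disc $U$ about $t_*$. Put $\lambda_j=N^{-1}\log(NP_j)$ on
$U$.

Passing to a subsequence, we may assume that our solutions satisfy $t\in U$
and $n\equiv n^0\pmod N$ for a fixed $n^0\in\Z^\rho$. The formula
\[y(t,n)=Q_{n^0}(t)+\exp\Big(\sum_j(n_j-n_j^0)\lambda_j(t)\Big)\]
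defines an analytic map from the affinoid $U\times\{|n-n^0|\le|N|\}$ to
$\cG$. At each of our solutions it takes the value $Q_n(t)$.

Consider the closed analytic subset on which $(y(t,n),n)$ lies in the
closure of $Y$ in $\cG\times\A^\rho$. It has finitely many irreducible
components, so one of them contains solutions with infinitely many distinct
$t$. Both $t$ and $n$ are non-constant on this component. A general formal
curve in it therefore gives a non-degenerate arc $(y,n)$ contained in $Y$.

Along this arc we have $\nabla\lambda_j=\nabla(P_j(t))$ and
$\nabla y=\nabla(\sum n_j\lambda_j)$. So we may take $\zeta=0$. By
Corollary~\ref{cor:leaves},
\[\trdeg_\C\C(n,y,\zeta)\le\rho+2g+1-\max(2,\codim Z)\le2g.\]
This contradicts Proposition~\ref{prop:AS} with $r=0$, and the theorem is
proved.\qed

\section{Applications to divisibility sequences and linear series}
\label{s:apps}
We use the Skolem--Mahler--Lech theorem for algebraic groups, which is a
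case of the main theorem of \cite{BGT}. It says that if $\gamma$ is a point
of an algebraic group in characteristic zero, then the set of $n$ for which
$n\gamma$ lies in a given closed subset is the union of a finite set and
finitely many arithmetic progressions.

\begin{proof}[Proof of Corollary~\ref{cor:eds}]
Full monodromy implies that $A$ is geometrically simple. So the points
$nP$, with $n$ in any infinite arithmetic progression, are Zariski dense in
$A$. It follows that $nP\in Z$ for only finitely many $n$.

By Theorem~\ref{thm:finite}, the multiple points of all the $D_n$ lie in one
finite set. For $t$ in this set, the condition $\ord_tD_n\ge2$ says that
the image of $nP$ in the algebraic group
$\cN(\cO_{\Cb,t}/\mathfrak m_t^2)$ lies in a fixed closed subset. Now apply
the theorem just quoted, and take the union over these $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:series}]
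Let $e=\deg L'$. Let $Z$ be the image of $\Sym^eX$ in the Jacobian under
the map that sends a divisor to its class minus that of $L'$. Then
$\codim Z\ge2$. Over a dense open subset of $\Cb$, the fibers of the closure
of $Z$ are the corresponding loci for the curves $X_t$. So there
$L'_t\otimes L_t^n$ has a non-zero section exactly when $n[L]$ meets $Z$
over $t$. Apply Theorem~\ref{thm:finite} with $P=[L]$.
\end{proof}

\end{document}
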